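# Michel's conjecture and lens rigidity for generic metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n\ge3$ a $C^\infty$-generic simple Riemannian metric is boundary rigid: its boundary distance function determines it among all compact Riemannian manifolds. Possible counterexamples to Michel's conjecture have infinite codimension, even within a conformal class. We also prove that on any compact connected manifold with nonempty boundary of dimension $n\ge 3$, a generic $C^k$ metric, $k\ge 5n+20$, is determined by its lens data among all $C^k$ manifolds. The second result allows conjugate points, trapped geodesics and non-convex boundary. In neither result is the competitor assumed to be generic or close to the given metric.

## 1. Introduction

Unless stated otherwise, manifolds are smooth, compact and connected, with nonempty boundary and of dimension $n\ge3$. The notation $\partial M'=\partial M$ refers to a smooth identification. We call $(M,g)$ and $(M',g')$ *equivalent* if there is an isometry between them that is the identity on the boundary.

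Let $bd_g$ be the restriction of the distance of $(M,g)$ to $\partial M\times\partial M$. A smooth metric $g$ is *boundary rigid* if every smooth $(M',g')$ with $\partial M'=\partial M$ and $bd_{g'}=bd_g$ is equivalent to $(M,g)$. It is *simple* if the boundary is strictly convex and there are no trapped geodesics and no conjugate points. Simplicity is a $C^2$-open condition. Michel [Mi] conjectured that every simple metric is boundary rigid.

### Previous results

Pestov and Uhlmann [PU] proved the conjecture for surfaces. In higher dimensions, rigidity is known for domains in Euclidean space [Gr], in the open hemisphere [Mi], and in negatively curved symmetric spaces [BCG]. Burago and Ivanov [BI1, BI2] proved it for metrics close to Euclidean or hyperbolic ones. Ivanov [Iv1] proved Gromov–Hausdorff stability at Euclidean domains.

The most general known result is due to Stefanov, Uhlmann and Vasy [SUV], and assumes a foliation by strictly convex hypersurfaces. Recent examples show that simple manifolds need not have such a foliation [Am, La].

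For generic metrics, Stefanov and Uhlmann [SU2] proved *local* rigidity, in which the competitor must be close to the given metric. They also proved uniqueness for an open dense set of *pairs* of simple metrics. Neither statement excludes the possibility that every metric in some open set has a distant competitor with the same data.

For non-simple manifolds one uses *lens data*. Let $B_g\subset T^*\partial M$ be the open unit ball bundle. For $z=(p,\eta)\in B_g$, let $\gamma_z$ be the inward unit-speed geodesic from $p$ whose initial covector restricts to $\eta$. Let $\mathcal G_g\subset B_g$ be the open set of $z$ for which $\gamma_z$ returns to $\partial M$, and does so transversally at the first return time $\ell(z)$. Let $(p^+(z),\eta^+(z))\in T^*\partial M$ be the restriction of the exit covector.

We say that $g$ and $g'$ *have the same lens data* if they induce the same metric on the boundary and their maps $(\ell,p^+,\eta^+)$ agree on $\mathcal G_g\cap\mathcal G_{g'}$.

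In dimension $n\ge3$, lens rigidity is known under the foliation condition [SUV], and within classes of analytic metrics [Va, GGJ]. It is known locally for generic metrics with restrictions on conjugate points [SU3], and locally in negative curvature [CGL].

### New results

**Theorem A.** *Let $M$ be a closed ball of dimension $n\ge3$.*

1. *The smooth simple metrics on $M$ that are not boundary rigid form a meagre set in the $C^\infty$ topology.*
2. *Let $(g_\theta)_{\theta\in[0,1]^d}$, $d\ge0$, be a smooth family of metrics on $M$. Let $\mathcal F$ be a Fréchet space that is continuously embedded in $C^\infty(M)$ and dense in $C^0(M)$. Then the set of $u\in\mathcal F$ for which some $e^ug_\theta$ is simple and not boundary rigid is both meagre and shy.*

A set is *shy* if it lies in a Borel set all of whose translates are null for one compactly supported probability measure. Countable unions of shy sets are shy [HSY].

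Part (2) is what we mean by infinite codimension. It implies that one arbitrarily small conformal change makes every member of a compact finite-dimensional family of simple metrics boundary rigid. Taking for $\mathcal F$ the restrictions of real entire functions shows that real-analytic metrics which are rigid against all smooth competitors are dense among simple metrics.

**Theorem B.** *Let $M$ be any compact connected manifold with nonempty boundary, of dimension $n\ge3$, and let $k\ge5n+20$ be an integer. Let $\mathcal M$ be the space of all $C^k$ metrics on $M$, or of those in a given conformal class, with the $C^k$ topology. For all $g$ in a residual subset of $\mathcal M$, every manifold $(M',g')$ with a $C^k$ metric and the same lens data as $(M,g)$ is equivalent to $(M,g)$.*

Theorem A also removes the closeness assumption from the stability estimate of [SU2].

**Corollary C.** *For a residual set of smooth simple metrics $g$ the following holds. For every $\mu\in(0,1)$ and every $C^\infty$-compact set $\mathcal K$ of metrics on $M$, there is $C$ such that*
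$$\inf_\psi\|\psi^*g'-g\|_{C^2}\le C\|bd_{g'}-bd_g\|_{\infty}^\mu\qquad(g'\in\mathcal K),$$
*where $\psi$ ranges over diffeomorphisms fixing the boundary.*

We do not prove Michel's conjecture for every simple metric, and we do not show that the residual sets are open. Theorem B concerns finite $k$ only.

### Method

A metric depends on $n$ variables, while its data depend on $2n-2$. For $n\ge3$, the linearized data can therefore oscillate only in a proper cone of directions on the space of geodesics. This cone comes from the canonical relation of the X-ray transform [GS]. In $\mathbb R^3$ it is the characteristic cone of John's equation [Jo].

In Section 3 we show that inclusion of the cone of $g$ in that of $g'$ forces an isometry. So if $g'$ is an inequivalent competitor, there are many rapidly oscillating perturbations of $g$ that $g'$ cannot follow to first order. Section 4 makes this quantitative.

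It remains to control the nonlinear response of $g'$. In Section 5 we do this by counting metric entropy [KT], a device that Mandache [Ma] used to prove instability in an inverse problem. In Section 6 we use instead the ellipticity of the X-ray transform of a simple competitor [SU1]. Injectivity of that transform is not needed for either theorem.

## 2. Preliminaries

Fix $k\ge5n+20$. Metrics are at least $C^k$. A prime always refers to the competitor, and derivatives along curves are denoted by dots.

We embed each manifold in a closed one and extend tensors by a fixed continuous linear extension operator. The geodesic flow is then defined slightly beyond the boundary. It is $C^{k-1}$, and on compact time intervals it depends continuously in $C^{k-1}$ on the metric.

For a tensor $h$ on a manifold with boundary, $\|h\|_{-j}$ denotes the $H^{-j}$ norm of its extension *by zero*. This is equivalent to the norm dual to $H^j$ of the manifold with boundary.

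We use two standard reductions.

- Up to diffeomorphisms fixing the boundary, there are only countably many $M'$ with $\partial M'=\partial M$. Indeed, there are countably many compact manifolds and countably many isotopy classes of boundary identifications. We may therefore fix $M'$.
- If $g$ is smooth and simple, and $g'$ is smooth with $bd_{g'}=bd_g$, then $g'$ is simple and has the same lens data. See [Mi], [Cr] and [Iv2, §1.2].

### The space of geodesics

The map $(z,t)\mapsto\dot\gamma_z(t)$, for $z\in\mathcal G_g$ and $0\le t\le\ell(z)$, is a $C^{k-1}$ diffeomorphism onto a relatively open subset of the unit tangent bundle $SM$. We write $z(v)$ for the first component of its inverse. By Santaló's formula the map takes $dz\,dt$ to Liouville measure, where $dz$ is the symplectic volume of $T^*\partial M$.

Each $\gamma_z$ has finitely many self-intersections, since uniqueness for the geodesic equation prevents the two velocities at a self-intersection from being parallel.

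The set $\mathcal G_g$ has full measure in $B_g$. Indeed, almost every $\gamma_z$ returns to the boundary because $SM$ has finite volume. Also, the velocities of geodesics that are somewhere tangent to $\partial M$ lie in a $C^1$ image of a $(2n-2)$-manifold, which is null in $SM$.

Every interior point is reached by a shortest geodesic from the boundary. Approximating that geodesic, we see that *the geodesics from any dense subset of $\mathcal G_g$ have dense union in $M$.*

Let $\beta=\eta\cdot dp$ be the tautological form of $T^*\partial M$. A vector $J\in T_z\mathcal G_g$ gives a variation of $\gamma_z$ with variation field
$$J(t)+\beta(J)\dot\gamma_z(t),\tag{2.1}$$
where $J(t)$ is a normal Jacobi field. This identifies $T_z\mathcal G_g$ with the space of normal Jacobi fields, and $d\beta$ with the Wronskian. Put
$$V_t(z)=\{J\in T_z\mathcal G_g: J(t)=0\}.$$
This is a Lagrangian subspace. If $v=\dot\gamma_z(t)\in S_xM$, the differential of $v\mapsto z(v)$ maps $T_v(S_xM)$ isomorphically onto $V_t(z)$. We need two standard facts.

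**(J1)** For a Lagrangian subspace $L$, the set of $t\in[0,\ell(z)]$ with $L\cap V_t(z)\ne0$ is finite. This is the isolation of focal points.

**(J2)** The curve $t\mapsto V_t(z)$ in the Grassmannian is an immersion. This holds because $J(t)=0$ and $J\ne0$ imply $\nabla_tJ(t)\ne0$.

### Linearization

For a symmetric 2-tensor $h$, let
$$I_gh(z)=\int_0^{\ell(z)}h(\dot\gamma_z,\dot\gamma_z)\,dt.$$

**Lemma 2.1.** *Let $g_1,g_2$ lie in a sufficiently small $C^k$ ball about $g_0$, and put $h=g_2-g_1$.*

*(a) For $z$ near a given $z_0\in\mathcal G_{g_0}$, in a fixed boundary chart at the exit point,*
$$\ell_2-\ell_1-\eta_1^+\cdot(p_2^+-p_1^+)=\tfrac12I_{g_1}h+O(\|h\|_{C^1}^2).$$

*(b) If $g_0$ is simple, then for all pairs of boundary points*
$$bd_{g_2}-bd_{g_1}=\tfrac12I_{g_1}h+O(\|h\|_{C^1}^2),$$
*where $I_{g_1}h$ is taken along the $g_1$-geodesic joining them.*

*The implied constants are uniform.*

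*Proof.* Put $g_s=g_1+(s-1)h$ for $1\le s\le2$.

(a) For fixed $z$, the first variation formula gives
$$\partial_s\ell_s=\tfrac12I_{g_s}h+\eta_s^+\cdot\partial_sp_s^+.$$
By Gronwall's inequality and transversality, the geodesic, its velocity, $\ell_s$, $p_s^+$ and $\eta_s^+$ have $s$-derivatives $O(\|h\|_{C^1})$. Replacing $I_{g_s}h$ by $I_{g_1}h$ and $\eta_s^+$ by $\eta_1^+$ therefore costs $O(\|h\|_{C^1}^2)$. Integrate in $s$.

(b) (Cf. [SU1].) Let $\gamma_s:[0,1]\to M$ be the $g_s$-geodesic between the two points. Then
$$\partial_s\,bd_{g_s}=\frac12\int_0^1\frac{h(\dot\gamma_s,\dot\gamma_s)}{|\dot\gamma_s|_{g_s}}\,dt.$$
The field $\partial_s\gamma_s$ vanishes at both ends and solves the Jacobi equation with a source of size $O(\|h\|_{C^1}|\dot\gamma_s|^2)$. By compactness and the absence of conjugate points, its $C^1$ norm obeys the same bound. Hence $\partial_s^2bd_{g_s}=O(\|h\|_{C^1}^2)$. ∎

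## 3. The cone of vanishing Jacobi fields determines the manifold

Suppose $g$ and $g'$ have the same lens data. The set $\mathcal G=\mathcal G_g\cap\mathcal G_{g'}$ is open and dense in $B_g$. For $z\in\mathcal G$, the spaces $V_t(z)$ and $V'_s(z)$ lie in the same symplectic vector space.

Call the pair $(g,g')$ **separated** if, for some $z\in\mathcal G$ and $t\in(0,\ell(z))$,
$$V_t(z)\not\subset\bigcup_{0\le s\le\ell(z)}V'_s(z).$$

Let $S_g$ be the scalar curvature, and define the $C^2$ map
$$\Theta_g=(S_g,\Delta_gS_g,\dots,\Delta_g^{2n}S_g):M\to\mathbb R^{2n+1}.$$

**Proposition 3.1.** *Suppose that $g,g'$ have the same lens data and are not separated. If both are smooth and simple, or if $\Theta_g$ is an embedding, then they are equivalent.*

*Proof.* Regard $\mathcal D=\{(z,t):z\in\mathcal G,\ 0<t<\ell(z)\}$ as an open subset of $SM$.

**Step 1: matching the Lagrangians.** Let $(z,t)\in\mathcal D$. By hypothesis and (J1), $V_t(z)$ is the union of finitely many subspaces $V_t(z)\cap V'_s(z)$. A real vector space is not a finite union of proper subspaces, so $V_t(z)=V'_s(z)$ for some $s$. Thus the set
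$$R=\{(z,t,s):(z,t)\in\mathcal D,\ 0\le s\le\ell(z),\ V_t(z)=V'_s(z)\}$$
projects onto $\mathcal D$.

By (J2), near any point of $R$ some coordinate of $V'_s(z)$ in the Grassmannian has nonzero $s$-derivative. By the implicit function theorem, $R$ is locally *contained* in the graph of a $C^2$ function $s(z,t)$.

So $R$ is a countable union of compact sets, each contained in such a graph. By Baire's theorem, the interiors of their projections have dense union in $\mathcal D$. Near each point of this union there is a $C^2$ function $s$ with $(z,t,s(z,t))\in R$.

**Step 2: such a function comes from a local isometry.** Let $s$ be such a function on a small open set $W\subset\mathcal D$ whose fibres over $M$ are connected. Put
$$\tau=s-t,\qquad P(z,t)=\gamma'_z(s),\qquad\Psi(z,t)=\dot\gamma'_z(s).$$
By (2.1), a tangent vector $Y=(J,\delta t)$ is tangent to a fibre $S_xM$ exactly when $J\in V_t(z)$ and $\beta(J)+\delta t=0$. In that case $J\in V'_s(z)$, so (2.1) for $g'$ gives $dP(Y)=d\tau(Y)\Psi$.

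Thus $dP=\Psi\,d\tau$ on each fibre. Taking the exterior derivative in a chart of $M'$ gives $d\Psi\wedge d\tau=0$ on the fibre.

Suppose the restriction of $d\tau$ to a fibre is nonzero at some point. Since $n-1\ge2$, there is a fibre vector $Y\ne0$ with $d\tau(Y)=0$. Then $dP(Y)=0$ and $d\Psi(Y)=0$. But $(z,s)$ are local coordinates on $SM'$, so $J=0$, and then $\delta t=-\beta(J)=0$. This contradicts $Y\ne0$.

Hence $\tau=\tau(x)$ and $P=F(x)$ depend only on the base point. Differentiating along the geodesic flow gives $dF(v)=(1+d\tau(v))\Psi(v)$. Therefore
$$(F^*g')(v,v)=(1+d\tau(v))^2$$
on a nonempty open subset of $S_xM$, and by analyticity on all of $S_xM$. Comparing $v$ and $-v$ gives $d\tau=0$. We conclude that
$$\tau\text{ is locally constant},\qquad F^*g'=g,\qquad dF(v)=\Psi(v).\tag{3.1}$$
The transformation law for Christoffel symbols shows that $F$ is $C^{k+1}$, and smooth if the metrics are smooth.

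**Step 3: the simple case.** Here $\mathcal D$ is the whole unit tangent bundle of the interior, and the spaces $V'_s(z)$ are pairwise distinct. So $s(z,t)$ is unique. It is continuous by compactness, and $C^2$ by the local graph property of Step 1.

By (3.1), $s-t$ is constant. Since $0\le s\le\ell(z)$ for all $t\in(0,\ell(z))$, the constant is zero. The spheres $S_xM$ are connected, so we obtain a local isometry $F$ between the interiors with $F(\gamma_z(t))=\gamma'_z(t)$.

As $V_t=V'_t$, exchanging the two metrics gives an inverse of $F$. In boundary normal coordinates $F$ is the identity. It therefore extends to a smooth isometry fixing the boundary.

**Step 4: the case where $\Theta_g$ is an embedding.** For $z\in\mathcal G$ put $c=\Theta_g\circ\gamma_z$ and $c'=\Theta_{g'}\circ\gamma'_z$. By (3.1), for a dense set of $(z,t)$ there is $s\in[0,\ell(z)]$ with
$$c'(s)=c(t),\qquad\dot c'(s)=\dot c(t).\tag{3.2}$$
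By taking limits, this holds for every $z\in\mathcal G$ and every $t\in[0,\ell(z)]$.

Fix $z$. Let $\Lambda\subset[0,\ell]$ be the compact set of $s$ for which (3.2) has a solution $t$. The map $t\mapsto(c(t),\dot c(t))$ is injective, so $t=T(s)$ defines a continuous surjection $T:\Lambda\to[0,\ell]$.

For $s_1,s_2\in\Lambda$ we have $c'(s_1)-c'(s_2)=c(Ts_1)-c(Ts_2)$. Both curves are $C^1$, their velocities match by (3.2), and $|\dot c|$ is bounded below. Hence
$$\frac{Ts_1-Ts_2}{s_1-s_2}\longrightarrow1\quad\text{uniformly as }|s_1-s_2|\to0.$$
In particular $T$ does not increase Lebesgue measure. So the closed set $\Lambda$ has measure $\ell$ and equals $[0,\ell]$. Then $T$ has derivative $1$ everywhere, and so it is the identity. We have proved
$$\Theta_{g'}\circ\gamma'_z=\Theta_g\circ\gamma_z\qquad(z\in\mathcal G).$$

The geodesics $\gamma'_z$ have dense union. Hence $G=\Theta_g^{-1}\circ\Theta_{g'}:M'\to M$ is a well-defined $C^2$ map. It satisfies $G\circ\gamma'_z=\gamma_z$ and fixes the boundary.

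The forms $G^*g$ and $g'$ agree on an open subset of $SM'$ with dense projection to $M'$, so they agree everywhere. Thus $G$ is a local diffeomorphism taking interior to interior and boundary to boundary. By compactness it is a covering. A boundary point has exactly one preimage, so $G$ is an isometry. ∎

**Lemma 3.2.** *The metrics $g\in\mathcal M$ for which $\Theta_g$ is an embedding form an open dense set.*

*Proof.* Openness is clear. For density, extend $g$ to an open neighbourhood of $M$. Choose a finite-dimensional space $\mathcal P$ of smooth functions that realizes arbitrary $(4n+3)$-jets at any two distinct points. Polynomials of high degree in a Euclidean embedding will do.

Write $\Theta_u=\Theta_{e^{2u}g}$ for $u\in\mathcal P$. The derivative of its $i$-th component, $0\le i\le 2n$, in the direction $\varphi$ is
$$-2(n-1)\Delta^{i+1}\varphi+\text{terms of lower order in }\varphi.$$
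These operators have distinct orders. Their values at a point are therefore linearly independent functionals of the jet of $\varphi$, and so are their derivatives along a nonzero vector.

It follows that the $C^1$ maps
$$(u,x_1,x_2)\mapsto\Theta_u(x_1)-\Theta_u(x_2)\quad(x_1\ne x_2),\qquad(u,v)\mapsto d\Theta_u(v)\quad(|v|_g=1)$$
are submersions to $\mathbb R^{2n+1}$. Their zero sets have dimension less than $\dim\mathcal P$, so they project to null sets in $\mathcal P$. Thus $\Theta_u$ is an injective immersion for almost every $u$. ∎

## 4. Perturbations that a separated competitor cannot follow

**Proposition 4.1.** *Let $(g_0,g_0')$ be a separated pair. There are open $C^k$ balls $\mathcal U\ni g_0$ and $\mathcal U'\ni g_0'$, and positive constants $c,C,\lambda_0$, with the following property. For each $\lambda\ge\lambda_0$ there are a finite-dimensional Euclidean space $\mathcal T_\lambda$ and a linear map $\mathcal T_\lambda\ni f\mapsto u_f\in C^\infty(M)$ such that*
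$$\dim\mathcal T_\lambda\ge c\lambda^{n-1},\qquad\|u_f\|_{C^j}\le C\lambda^{j+n}|f|\quad(0\le j\le k).\tag{4.1}$$
*Moreover, suppose that for $i=1,2$ the metrics $g_i\in\mathcal U$ and $g_i'\in\mathcal U'$ have the same lens data. Put $h=g_2-g_1$ and $h'=g_2'-g_1'$. Then for every $f\in\mathcal T_\lambda$,*
$$\lambda^{-1}|f|\le C\Big(\lambda^{n+3-k}\|h'\|_{-1}+\|h'\|_{C^1}^2+\|h\|_{C^1}^2+\|h-u_fg_1\|_{C^0}\Big).\tag{4.2}$$

*Proof.* **Coordinates.** Choose $J_0\in V_{t_0}(z_0)$ outside the closed set $\bigcup_sV'_s(z_0)$. After moving $t_0$ and $J_0$ slightly, we may assume that $\gamma_{z_0}$ visits $x_0=\gamma_{z_0}(t_0)$ only once.

Take smooth coordinates $(y,r)\in\mathbb R^{n-1}\times\mathbb R$ centred at $x_0$ with $dr(\dot\gamma_{z_0}(t_0))>0$. Choose a small interior box $\{|y|\le r_1,\ |r|\le r_0\}$ with $r_0\ll r_1$. For $(g,z)$ near $(g_0,z_0)$, the $g$-geodesic $\gamma_z$ meets the box in a single arc. This arc is a graph over $r\in[-r_0,r_0]$ and lies in $\{|y|<r_1/2\}$.

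Let $y_g(z)$ and $\omega_g(z)$ be the values of $y$ and $dy/dr$ on the arc at $r=0$. Then $\kappa_g=(y_g,\omega_g)$ is a $C^{k-1}$ chart near $z_0$, depending continuously on $g$. Write $\kappa_{g_0}(z_0)=(0,\omega_0)$.

At $z_0$ the kernel of $dy_{g_0}$ is $V_{t_0}(z_0)$. This space is Lagrangian, so $d\beta(J_0,\cdot)=\xi_0\cdot dy_{g_0}$ for some $\xi_0\in\mathbb R^{n-1}\setminus\{0\}$. Each $V'_s(z_0)$ is Lagrangian and does not contain $J_0$. So this covector does not vanish on any $V'_s(z_0)$.

By compactness, we can choose a compact neighbourhood $O$ of $z_0$, a closed ball $\Xi\not\ni0$ centred at $\xi_0$, and balls $\mathcal U,\mathcal U'$ as follows. For all $g\in\mathcal U$ and $g'\in\mathcal U'$ we have $O\subset\mathcal G_g\cap\mathcal G_{g'}$, Lemma 2.1(a) applies on $O$, and
$$\big|(\xi\cdot dy_g)|_{V'_s(z)}\big|\ge c\qquad(\xi\in\pm\Xi,\ z\in O,\ 0\le s\le\ell_{g'}(z)).\tag{4.3}$$

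Fix a smooth function $a(y,\omega)\ge0$ with $a(0,\omega_0)>0$, supported in a small ball. After shrinking $\mathcal U$, that ball lies in $\kappa_g(\operatorname{int}O)$ for every $g\in\mathcal U$. Fix $L>0$ so small that $a>0$ on $[-L/2,L/2]^{n-1}\times\{\omega_0\}$.

**The perturbations.** Let $\mathcal T_\lambda$ be the space of real trigonometric polynomials
$$f(y)=\sum_\xi f_\xi e^{i\xi\cdot y},\qquad\xi\in\tfrac{2\pi}{L}\mathbb Z^{n-1}\cap(\lambda\Xi\cup-\lambda\Xi),$$
with norm $|f|^2=\sum|f_\xi|^2$. For large $\lambda$ its dimension is comparable to $\lambda^{n-1}$. In particular $\sum|f_\xi|\le C\lambda^n|f|$.

Choose a smooth $\chi_1(y)$ supported in $\{|y|<r_1\}$ and equal to $1$ for $|y|\le r_1/2$. Choose a smooth $\chi_2\ge0$ supported in $[-1,1]$ with integral $1$. Put
$$u_f(y,r)=\chi_1(y)\,\chi_2(\lambda r/\varepsilon)\,f(y),$$
where $\varepsilon>0$ will be fixed independently of $\lambda$. Then (4.1) holds.

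We test the data against the function
$$w(z)=a(\kappa_{g_1}(z))\,f(y_{g_1}(z)).$$
It is supported in $O$ and satisfies $\|w\|_{L^1}\le C|f|$.

**Lower bound for $g_1$.** Write the arc of the $g_1$-geodesic with coordinates $(y,\omega)$ as $r\mapsto(Y(y,\omega,r),r)$. Then
$$\int I_{g_1}(u_fg_1)\,w\,dz=\int\chi_2(\lambda r/\varepsilon)\left[\iint f(Y(y,\omega,r))\,f(y)\,a\,\jmath\,dy\,d\omega\right]dr.$$
Here $\jmath$ is the product of the arclength factor and the Jacobian of $\kappa_{g_1}^{-1}$. It lies between two positive constants.

If $f(Y)$ is replaced by $f(y)$, the bracket is at least $c|f|^2$, by Parseval's identity and the choice of $L$.

For small $r$ the map $y\mapsto Y(y,\omega,r)$ is $C^1$-close to the identity, and it equals the identity at $r=0$. Also $\|\nabla f\|_{L^2}\le C\lambda|f|$ on a fixed bounded set. Integrating $\partial_r(f\circ Y)$ therefore gives
$$\|f(Y(\cdot,\cdot,r))-f\|_{L^2(\operatorname{supp}a)}\le C|r|\lambda|f|\le C\varepsilon|f|\qquad(|r|\le\varepsilon/\lambda).$$
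These constants do not depend on $\varepsilon$. Fixing $\varepsilon$ small, we obtain
$$\int I_{g_1}(u_fg_1)\,w\,dz\ge c\lambda^{-1}|f|^2.\tag{4.4}$$

**Upper bound for $g_1'$.** By Santaló's formula,
$$\int(I_{g_1'}h')\,w\,dz=\int_{M'}\langle h',H\rangle\,d\mathrm{vol}_{g_1'},\qquad H(x)=\int_{S_xM'}w(z(v))\,v\otimes v\,dv.$$
The last integrand is taken to be zero off the geodesics issuing from $O$.

Expanding $f$ writes $H$ as a sum of oscillatory integrals, with coefficients $f_\xi$ and phases $\xi\cdot y_{g_1}(z(v))$. Since the geodesics from $O$ enter and exit transversally, the amplitudes are uniformly $C^{k-1}$ on $SM'$, up to the boundary. So are the phases divided by $\lambda$, near the support of the amplitudes. By (4.3), the gradient of each phase along $S_xM'$ has length at least $c\lambda$.

Differentiate at most once in $x$, which costs a factor $\lambda$. Then integrate by parts $k-2$ times on the sphere. This gives $\|H\|_{C^1}\le C\lambda^{3-k}\sum|f_\xi|$, and hence
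$$\left|\int(I_{g_1'}h')\,w\,dz\right|\le C\lambda^{n+3-k}\|h'\|_{-1}|f|.\tag{4.5}$$

**Conclusion.** The left side of the formula in Lemma 2.1(a) depends only on lens data. So on $O$ we have $I_{g_1}h=I_{g_1'}h'+O(\|h\|_{C^1}^2+\|h'\|_{C^1}^2)$, and therefore
$$|I_{g_1}(u_fg_1)-I_{g_1'}h'|\le C\big(\|h\|_{C^1}^2+\|h'\|_{C^1}^2+\|h-u_fg_1\|_{C^0}\big).$$
Pairing with $w$ and using (4.4) and (4.5) gives (4.2). ∎

## 5. Proof of Theorem B

The separated pairs form a separable metric space. So countably many of the products $\mathcal U\times\mathcal U'$ from Proposition 4.1 cover them. By Proposition 3.1 and Lemma 3.2, it suffices to show that for each such product the set
$$E=\{g\in\mathcal M\cap\mathcal U:\text{ some }g'\in\mathcal U'\text{ has the same lens data as }g\}$$
is nowhere dense in $\mathcal M$.

Suppose that $E$ is dense in a neighbourhood of some $g_*\in\mathcal M$. Let $\lambda$ be large, and put
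$$\rho=\lambda^{-k-n-1},\qquad\delta=\lambda^{-3(k-1)/5}.$$

Choose a maximal set of points at mutual distances at least $\rho$ in the ball of radius $2\rho$ in $\mathcal T_\lambda$. By volume comparison it has at least $2^{c\lambda^{n-1}}$ elements. For each element $f$, (4.1) shows that $(1+u_f)g_*$ is within $C/\lambda$ of $g_*$ in $C^k$. So we can choose $g_f\in E$ with
$$\|g_f-(1+u_f)g_*\|_{C^k}\le\lambda^{-2k}.$$
Choose also a competitor $g_f'\in\mathcal U'$ with the same lens data as $g_f$.

By the Kolmogorov–Tikhomirov estimate [KT], a bounded subset of $C^k$ on a compact $n$-manifold can be covered by $\exp(C\delta^{-n/(k-1)})$ sets of $C^1$-diameter at most $\delta$. For our $\delta$ this number is $\exp(C\lambda^{3n/5})$.

Since $n\ge3$, we have $3n/5<n-1$. Hence for large $\lambda$ there are two distinct elements $f_1,f_2$ with $\|g'_{f_2}-g'_{f_1}\|_{C^1}\le\delta$.

Apply (4.2) with $g_i=g_{f_i}$, $g_i'=g'_{f_i}$ and $f=f_2-f_1$. We have $|f|\ge\rho$. By (4.1),
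$$\|h\|_{C^1}\le C\lambda^{-k},\qquad\|h-u_fg_1\|_{C^0}\le C\lambda^{-2k}.$$
Therefore
$$\lambda^{-k-n-2}\le C\big(\lambda^{n+3-k}\delta+\delta^2+\lambda^{-2k}\big).$$
For $k\ge5n+20$,
$$\tfrac35(k-1)>2n+5,\qquad\tfrac65(k-1)>k+n+2,\qquad2k>k+n+2.$$
So the right side is $o(\lambda^{-k-n-2})$ as $\lambda\to\infty$, a contradiction. ∎

## 6. Proof of Theorem A

The preceding count does not work in the $C^\infty$ topology, because the perturbations would have to be small in norms of much higher order than $k$. We replace it by an estimate showing that a simple competitor is controlled by its data and finitely many parameters.

### 6.1. A linear estimate

The following is a weak-norm version of an estimate of Stefanov and Uhlmann [SU1]. Compare also [Le].

**Lemma 6.1.** *Let $g_0'$ be a smooth simple metric on $M'$. For every smooth $g'$ in some $C^2$ neighbourhood of $g_0'$ there is $A(g')<\infty$ such that*
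$$\|h'\|_{-1}\le A(g')\big(\|I_{g'}h'\|_\infty+\|h'\|_{-2}\big)$$
*for all smooth symmetric 2-tensors $h'$ with $\operatorname{div}_{g_0'}h'=0$.*

We will not need any uniformity of $A(g')$.

*Proof.* Put $\mathcal E=\|I_{g'}h'\|_\infty+\|h'\|_{-2}$. Extend $(M',g')$ to simple manifolds $M'\Subset M_1\Subset M_2$, and extend $h'$ by zero. Let $D$ be the symmetrized covariant derivative on 1-forms, and let $N=I^*I$ be the normal operator of $M_2$. A geodesic of $M_2$ meets $M'$ in at most one segment, so $\|Nh'\|_\infty\le C\mathcal E$.

By [SU1], $N$ is a classical pseudodifferential operator of order $-1$ in the interior of $M_2$, and the kernel of its principal symbol is exactly the range of the symbol of $D$. Hence there are properly supported operators $Q,P,K$, of orders $1,-1,-1$, such that
$$h'=QNh'+DPh'+Kh'\quad\text{on }M_1.$$
The 1-form $v=Ph'\in H^1(M_1)$ therefore satisfies
$$\|h'-Dv\|_{H^{-1}(M_1)}+\|v\|_{H^{-1}(M_1)}\le C\mathcal E,\tag{6.1}$$
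where $H^{-1}$ of a domain is the dual of $H^1_0$.

On the collar $\Omega=\operatorname{int}M_1\setminus M'$ we use Korn's inequality in the form
$$\|v\|_{L^2(\Omega)}\le C\big(\|Dv\|_{H^{-1}(\Omega)}+\|v\|_{H^{-1}(\Omega)}\big).$$
To see this, note that in coordinates every second derivative of $v$ is a combination of first derivatives of $\partial_iv_j+\partial_jv_i$. Then apply twice Nečas's inequality [Ne] for smooth bounded domains, $\|u\|_{H^j}\le C(\|\nabla u\|_{H^{j-1}}+\|u\|_{H^{j-1}})$, with $j=-1$ and $j=0$. Since $h'=0$ on $\Omega$, (6.1) now gives $\|v\|_{L^2(\Omega)}\le C\mathcal E$.

Let $\psi\in H^1(M')$ be a symmetric tensor with $\operatorname{div}_{g'}\psi=0$. Extend it boundedly to $\tilde\psi\in H^1_0(M_1)$. In the $L^2$ pairing of $g'$,
$$|\langle h',\psi\rangle|=\big|\langle h'-Dv,\tilde\psi\rangle_{M_1}-\langle v,\operatorname{div}_{g'}\tilde\psi\rangle_\Omega\big|\le C\mathcal E\|\psi\|_{H^1}.\tag{6.2}$$

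Finally, let $\varphi\in H^1(M')$ be any symmetric tensor. Let $D_0$ be the symmetrized derivative of $g_0'$. Let $B$ be the bundle map for which the $L^2$ pairings satisfy $\langle\cdot,B\,\cdot\rangle_{g'}=\langle\cdot,\cdot\rangle_{g_0'}$. The operator
$$\operatorname{div}_{g'}BD_0:H^2\cap H^1_0\to L^2$$
is an isomorphism when $g'=g_0'$ [Sh, §3.3], and hence also for nearby $g'$.

So we can write $\varphi=\psi+BD_0\alpha$, with $\operatorname{div}_{g'}\psi=0$, $\alpha|_{\partial M'}=0$ and $\|\psi\|_{H^1}\le C\|\varphi\|_{H^1}$. Since $\operatorname{div}_{g_0'}h'=0$,
$$\langle h',BD_0\alpha\rangle_{g'}=\langle h',D_0\alpha\rangle_{g_0'}=0.$$
Thus (6.2) gives $|\langle h',\varphi\rangle|\le C\mathcal E\|\varphi\|_{H^1}$, which is the claim. ∎

### 6.2. A countable decomposition

Let $(g_0,g_0')$ be an inequivalent pair of smooth simple metrics with the same boundary distance function. By Proposition 3.1 it is separated. Take $\mathcal U,\mathcal U'$ from Proposition 4.1, small enough that they consist of simple metrics and that Lemmas 2.1(b) and 6.1 apply.

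We use the gauge theorem of Croke, Dairbekov and Sharafutdinov [CDS, Theorem 2.1]. It says that if $g'$ is sufficiently $C^{k+1,\alpha}$-close to $g_0'$, where $0<\alpha<1$, then $\operatorname{div}_{g_0'}(\phi^*g')=0$ for some diffeomorphism $\phi$ that fixes the boundary and lies in a prescribed $C^{k+1,\alpha}$ neighbourhood of the identity. This equation is a strongly elliptic Dirichlet problem for $\phi$, so $\phi$ is smooth when $g'$ is.

Hence there is a $C^\infty$ neighbourhood $\mathcal W$ of $g_0'$ each of whose members is equivalent to a smooth $g_0'$-divergence-free metric in $\mathcal U'$.

Countably many products $\mathcal U\times\mathcal W$ cover all inequivalent pairs. So every simple metric that is not boundary rigid is the first component of a pair in one of countably many sets
$$\{(g,g')\in\mathcal U\times\mathcal U':\ g,g'\text{ smooth},\ bd_g=bd_{g'},\ \operatorname{div}_{g_0'}g'=0\}.$$
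Subdivide each set according to an integer bound $A\ge A(g')$. Then subdivide it into countably many **pieces** of $C^k$-diameter so small, depending on $A$, that the absorption below is valid.

Fix a piece $Z$. Take two pairs $(g_i,g_i')\in Z$, with differences $h,h'$. Since $(n+1)/(k+1)\le1/4$ and $\mathcal U'$ is bounded in $C^k$, Sobolev embedding and interpolation between $H^{-1}$ and $H^k$ give
$$\|h'\|_{C^1}^2\le C\|h'\|_{H^n}^2\le C\|h'\|_{-1}^{3/2}.\tag{6.3}$$
Also
$$\|bd_{g_2'}-bd_{g_1'}\|_\infty=\|bd_{g_2}-bd_{g_1}\|_\infty\le C\|h\|_{C^0}.$$
Lemmas 2.1(b) and 6.1, applied at $g_1'$, now yield
$$\|h'\|_{-1}\le A\big(C\|h\|_{C^0}+C\|h'\|_{-1}^{3/2}+\|h'\|_{-2}\big).$$

On a small enough piece, the middle term contributes at most $\frac14\|h'\|_{-1}$. Since $H^{-1}$ embeds compactly in $H^{-2}$, there is a continuous linear map $\pi:H^{-1}\to\mathbb R^m$, for some $m$, with
$$\|h'\|_{-2}\le(4A)^{-1}\|h'\|_{-1}+|\pi h'|.$$
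Therefore
$$\|h'\|_{-1}\le C\big(\|h\|_{C^0}+|\pi h'|\big).\tag{6.4}$$

Let $\widehat Z$ be the closure of $\{(g,\pi g'):(g,g')\in Z\}$ in $C^k\times\mathbb R^m$, and let $X$ be its projection to $C^k$. The second coordinate is bounded, so $X$ is closed. The countably many sets $X$ cover all simple metrics that are not boundary rigid.

Insert (6.3) and (6.4) into (4.2), and pass to the closure. For $(g_i,q_i)\in\widehat Z$, put $h=g_2-g_1$ and $\sigma=\|h\|_{C^0}+|q_2-q_1|$. Then for all $\lambda\ge\lambda_0$ and $f\in\mathcal T_\lambda$,
$$\lambda^{-1}|f|\le C\big(\lambda^{n+3-k}\sigma+\sigma^{3/2}+\|h\|_{C^1}^2+\|h-u_fg_1\|_{C^0}\big).\tag{6.5}$$
The constant $C$ depends only on the piece.

### 6.3. Each set $X$ has infinite codimension

**Lemma 6.2.** *Given $X$, $d$ and $\mathcal F$, there are $\lambda$ and a linear map $\mathcal T_\lambda\ni f\mapsto\tilde u_f\in\mathcal F$ such that, for every smooth family $(g_\theta)_{\theta\in[0,1]^d}$, the set*
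$$\{f\in\mathcal T_\lambda:\ e^{\tilde u_f}g_\theta\in X\text{ for some }\theta\}$$
*has Lebesgue measure zero.*

*Proof.* For any $\lambda$, density of $\mathcal F$ lets us choose a linear map with $\|\tilde u_f-u_f\|_{C^0}\le\lambda^{-2}|f|$.

Consider two triples $(f_i,\theta_i,q_i)$, with the $f_i$ in a fixed bounded set, such that $g_i=e^{\tilde u_{f_i}}g_{\theta_i}$ satisfies $(g_i,q_i)\in\widehat Z$. Put
$$f=f_2-f_1,\qquad\nu=|\theta_2-\theta_1|+|q_2-q_1|.$$
Then
$$\|h-\tilde u_fg_1\|_{C^1}\le C_1(|f|^2+\nu).$$
Here and below, $C_1$ may depend on $\lambda$, the linear map, the family and the bounded set.

The metric $g_1$ lies in the closure of $\mathcal U$, and $\nu$ is bounded. So (4.1) and (6.5) give
$$\lambda^{-1}|f|\le C\big(\lambda^{2n+3-k}+\lambda^{-2}\big)|f|+C_1\big(|f|^{3/2}+\nu\big),$$
where $C$ still depends only on the piece.

Fix $\lambda$ so large that the first term on the right is at most $\frac12\lambda^{-1}|f|$, and so that $\dim\mathcal T_\lambda>d+m$. This choice does not depend on the family. When $|f_2-f_1|$ is small enough, the term $|f|^{3/2}$ is absorbed too, and we obtain
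$$|f_2-f_1|\le C_1\big(|\theta_2-\theta_1|+|q_2-q_1|\big).$$
Thus the set in question is locally a Lipschitz image of a subset of $\mathbb R^{d+m}$. Since $\dim\mathcal T_\lambda>d+m$, it is null. ∎

*Proof of Theorem A.* Apply Lemma 6.2 with $d=0$ and $\mathcal F=C^\infty(M)$. It shows that every smooth metric is a $C^\infty$ limit of metrics outside $X$. So the smooth metrics in $X$ form a closed nowhere dense set. Taking the countable union over the pieces proves (1).

For (2), the set
$$\{u\in\mathcal F:\ e^ug_\theta\in X\text{ for some }\theta\}$$
is closed, because $[0,1]^d$ is compact. Given $u_0\in\mathcal F$, apply Lemma 6.2 to the family $e^{u_0}g_\theta$. It shows that $u_0+\tilde u_f$ lies outside this set for almost every $f$.

Hence the set is nowhere dense. Moreover, all its translates are null for the image of normalized Lebesgue measure on the unit ball of $\mathcal T_\lambda$, so it is shy. Taking the countable union proves (2). ∎

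*Proof of Corollary C.* By [SU2, Theorems 1, 2 and 5], there is a $C^\infty$-open dense set of simple metrics $g$ for which the estimate holds, for each $\mu<1$, for all $g'$ in a $C^\infty$ neighbourhood of $g$. Take such a $g$ that is also boundary rigid. By Theorem A these metrics form a residual set.

Suppose the estimate fails on $\mathcal K$. Then there are $g_j'\to g_\infty'$ in $\mathcal K$ for which it fails with constant $j$. The left side is bounded, so $bd_{g_\infty'}=bd_g$. By rigidity, $\psi^*g_\infty'=g$ for some smooth $\psi$ fixing the boundary. Then $\psi^*g_j'\to g$ in $C^\infty$, which contradicts the local estimate. ∎
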